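\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\title{Klt singularities of bounded multiplicity and index are Cohen-Macaulay in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\g{\mathfrak{g}}
\def\M{\mathcal{M}}
\def\T{\mathcal{T}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Jac}{Jac}
\renewcommand\labelenumi{(\arabic{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
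\maketitle

Elkik proved that klt singularities in characteristic zero are Cohen-Macaulay \cite{Elkikrat}. In characteristic $p$, this fails even for terminal singularities. Totaro gave examples of dimension 3 for $p=2$, 3, and 5 \cite{Totarokodaira,Totaro}, and Yasuda gave examples for every $p$, of dimension about $\sqrt{2p}$ \cite{Yasuda}. The natural question is whether, in each dimension, only finitely many primes are bad. That holds in dimension 3, by Hacon--Witaszek and Arvidsson--Bernasconi--Lacini \cite{HW,ABL}. Their method uses the minimal model program and vanishing theorems for Fano varieties of one dimension less. Jiang recently proved such a vanishing theorem for 3-folds \cite{Jiang}. These tools are not available in high dimensions.

In this paper, we answer the question in every dimension for singularities of bounded multiplicity and index.

\begin{theorem}
\label{mainintro}
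Given $n$, $e$, and $r$, there is a number $p_0$ with the following property. Let $X$ be a klt variety of dimension $n$ over a field of characteristic $p>p_0$. Suppose that $rK_X$ is Cartier and that every local ring of $X$ has multiplicity at most $e$. Then $X$ is Cohen-Macaulay. So is $O_X(D)$, for every Weil divisor $D$ with $rD$ Cartier.
\end{theorem}

\begin{corollary}
\label{embedding}
Given $N$, there is a number $p_0$ with the following property. Over a perfect field of characteristic $p>p_0$, let $X$ be a subvariety of a smooth $N$-fold. If $X$ is canonical and $K_X$ is Cartier, then $X$ is Gorenstein.
\end{corollary}

We do not assume resolution of singularities or the minimal model program in characteristic $p$. The singularities in question do not form a bounded family, and they need not be $F$-pure, however large $p$ is. (Consider $x^3+y^3+z^3+w^m=0$ with $p\equiv 5\pmod 6$ and $m\geq p$.) So neither spreading out nor $F$-regularity explains these results. They follow from a statement which also covers log canonical singularities.

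\begin{theorem}
\label{centers}
Given $n$ and $e$, there is a number $p_0$ with the following property. Let $X$ be a normal variety of dimension $n$ over a field of characteristic $p>p_0$, with $K_X$ Cartier and all multiplicities at most $e$. Then each irreducible component of the non-Cohen-Macaulay locus of $X$ is the center of a divisor of discrepancy at most $-1$.
\end{theorem}

The bound on the multiplicity cannot be omitted from Theorem \ref{centers}, even for $n=3$. That follows from a variant of an example of Arvidsson--Bernasconi--Patakfalvi \cite[Theorem 1.3]{ABP}; see Remark \ref{wild}. In Theorem \ref{mainintro}, one expects that $p_0$ depends only on $n$. We do not prove that, and our $p_0$ is not effective.

For the proof, we write a sequence of counterexamples, with $p\to\infty$, as finite covers of power series rings, and pass to a limit in characteristic zero. Limits of this kind were used by de Fernex and Musta\c{t}\u{a} to study log canonical thresholds \cite{dFM}. Our limit is only semi-log canonical (slc), and the difficulty is that it could fail to be Cohen-Macaulay along a subset of positive dimension. For flat families in characteristic zero, Koll\'ar and Kov\'acs excluded that behavior by lifting local cohomology classes to nilpotent thickenings \cite{KK}. Our family is not known to be flat, and the relevant thickening is neither nilpotent nor noetherian. The key tool is Theorem \ref{lifting}, which lifts cohomology classes in that situation. Relative dimensions 0, 1, and 2 need separate arguments, using the Frobenius map, Zariski's main theorem, and Elkik's approximation theorem.

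\section{Notation}

We follow \cite{Kollarsings} for singularities of pairs. A {\it divisorial valuation} is a positive rational multiple of $\ord_E$, for a prime divisor $E$ on a normal birational model. The log discrepancy of a rational top-degree form $\theta$ at $\ord_E$ is $1+\ord_E\theta$; we extend this by homogeneity. On extending a valuation to a finite separable extension field, the log discrepancy of $\theta$ can only increase. It is unchanged if the characteristic is zero or greater than the degree.

A {\it cover} of degree $e$ of a scheme $U$ is a commutative $O_U$-algebra $\M$, locally free of rank $e$, with a linear map $\lambda\colon\M\to O_U$ such that the pairing $\lambda(vw)$ is perfect. It is {\it free} if $\M\cong O_U^e$ as a module. Its {\it different} is the section $J$ of $\M$ with $\tr(v)=\lambda(Jv)$ for all $v$. Write $\sum_{j=0}^e f_jT^{e-j}$ for the characteristic polynomial of $J$. Then $f_e$ is the discriminant, up to a unit.

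Let $A=k[[x_1,\ldots,x_n]]$, with maximal ideal $\m$. For a divisorial valuation $v$ over $A$, let $a(v)$ be the log discrepancy of $dx=dx_1\cdots dx_n$. Given a generically \'etale cover of a nonempty open subset of $\Spec A$, define
$$b(v)=a(v)-\max_{w|v}w(J)=a(v)-\max_{1\leq j\leq e}\frac{v(f_e)-v(f_{e-j})}{j}.$$
If the characteristic is zero or greater than $e$, this is the least log discrepancy of $dx/J$ at an extension $w$ of $v$. We say that a cover has {\it defect at most $c$} if it is generically \'etale and $b(v)\geq -c\,v(\m)$ for all $v$ centered at $\m$. It is {\it lc} if this holds with $c=0$, and {\it positive} if moreover the inequalities are strict.

If $g_1,\ldots,g_n$ is a system of parameters, then $A$ is a cover of $A'=k[[g_1,\ldots,g_n]]$. So a cover of the punctured spectrum of $A$ is also a cover of that of $A'$, with the same cohomology. We call this a {\it change of parameters}.

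\begin{lemma}
\label{defect}
Let $\M$ be a cover with defect at most $c\geq 0$.
\begin{enumerate}
\item A change of parameters preserves this condition, and also positivity, if the new degree of $\M$ is less than the characteristic.
\item The restriction of $\M$ to the generic hyperplane $x_n=\sum_{j<n}s_jx_j$, over the field $k(s_1,\ldots,s_{n-1})$, has defect at most $c+1$.
\item In characteristic zero, $b(v)\geq 0$ for all $v$ not centered at $\m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The form $dx/J$ is unchanged up to a unit, and $v(\m)\leq v(\m_{A'})$.

(2) Let $v$ be centered at the origin of the hyperplane, say with $v(x_1)=v(\m)$. We have
$$x_1\,ds_1\cdots ds_{n-1}\,dx_1\cdots dx_{n-1}=\pm\, ds_2\cdots ds_{n-1}\,dx_1\cdots dx_n.$$
The restriction $v|_A$ is divisorial, by Abhyankar's inequality. Its log discrepancy is at most that of $v$ on $\Spec A[s_2,\ldots,s_{n-1}]$, as one sees on a model of $A$ where $v|_A$ is a divisor. So $a(v)+v(\m)\geq a(v|_A)$.

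(3) On a log resolution of $\m$ and the $f_j$, each function $a(v)+c\,v(\m)-(v(f_e)-v(f_{e-j}))/j$ is the log discrepancy of a $\Q$-divisor with simple normal crossings (snc). If it were negative on some component, it would be negative on a weighted blow-up of the intersection of that component with the closed fiber.
\end{proof}

\section{Recognizing free covers}

For sections $v_1,\ldots,v_e,w_1,\ldots,w_e$ of a cover $\M$, we call $g=\det(\lambda(v_aw_b))$ a {\it Gram determinant}. By Cramer's rule, multiplication by $g$ on $\M$ factors through $O^e$, and the $v_a$ form a basis where $g\neq0$.

Now let $U$ be the punctured spectrum of $A=k[[x_1,\ldots,x_n]]$, with $n\geq3$. For a cover $\M$ of $U$, put $M=H^0(U,\M)$, and let $\g\subset A$ be the ideal generated by the Gram determinants. It contains a power of $\m$. The {\it middle cohomology} of $\M$ consists of the groups $H^j(U,\M)$ for $1\leq j\leq n-2$. By local duality, they have finite length, they all vanish if and only if $\M$ is free, and $\lambda$ and the residue give perfect pairings
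\begin{equation}
\label{pairing}
H^j(U,\M)\times H^{n-1-j}(U,\M)\to H^{n-1}(U,O)\to k.
\end{equation}

\begin{lemma}
\label{gram}
The ideal $\g$ kills the middle cohomology. Conversely, if $h\in A$ kills the middle cohomology, then $h^{ne}\in\g$.
\end{lemma}

\begin{proof}
The first statement follows from the factorization through $O^e$. For the second, $h$ kills $\operatorname{Ext}^i(M,A)$ for $i>0$, by duality. So $h^n$ kills the cone of $M^\vee\to R\Hom(M,A)$. Tensoring with $M$ shows that $h^n\cdot\mathrm{id}_M$ lies in the image of $M^\vee\otimes M$, say $h^n\cdot\mathrm{id}_M=\sum v_a\lambda(w_a\,\cdot\,)$. Take determinants and use the Cauchy--Binet formula.
\end{proof}

\begin{lemma}
\label{frobenius}
If $k$ has characteristic $p>0$ and $\M$ has defect at most $c$, then $\ord\g\leq\ord f_e\leq e(n+c)$, where $\ord$ is the $\m$-adic order.
\end{lemma}

\begin{proof}
The second inequality holds because $a(\ord)=n$. Let $\mathfrak f$ be the image of $\bigwedge^eM$ in its double dual, identified with $A$. Then $\g=\mathfrak f^2$. The relative Frobenius map $\mathrm{Fr}^*M\to M$ is generically an isomorphism of algebras. Comparing discriminants, its determinant $\Delta$ has order $(p-1)\ord(f_e)/2$. Since Frobenius is flat on $A$ and $M$ is self-dual, the transpose is a map $M\to\mathrm{Fr}^*M$. So $\Delta\mathfrak f\subset\mathfrak f^{[p]}$, which gives $2\ord\mathfrak f\leq\ord f_e$.
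\end{proof}

We next describe covers by finitely many equations. Fix $d\geq2$. For a $\Z[y_1,\ldots,y_d]$-algebra $P$, write $U_P=\Spec P-V(y_1,\ldots,y_d)$. A {\it presentation} of a cover $\M$ of $U_P$ is an embedding of $\M$ as a subbundle of a trivial bundle, with maps $\Pi_1,\ldots,\Pi_d$ from that bundle to $\M$ such that $\Pi_j|_{\M}=y_j$. If multiplication by each $y_j$ on $\M$ factors through a trivial bundle, then the direct sum of these bundles gives a presentation.

With the ranks fixed, presented covers are parametrized by a scheme which is affine and of finite type over $U_{\Z[y]}$. (Where $y_j\neq0$, one chooses the idempotent matrix $\Pi_j/y_j$, and then some tensors on its image.) Extend it to an affine scheme $\T$ of finite type over $\Z[y]$, whose coordinates include the matrix entries of the $\Pi_j$ and of the bilinear form $\lambda(\Pi_1v\cdot\Pi_1w)$. If $y$ is a regular sequence on $P$, then $O(U_P)=P$, and so presented covers of $U_P$ correspond to points $z\in\T(P)$. Over $U_{\Z[y]}$, the scheme $\T$ is smooth at each point where the fiber of $\M$ is a local complete intersection. Indeed, such finite algebras are unobstructed, and the other data lift as well.

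Let $B$ be any ring, and let $\M$ be a presented cover over $P=B[[y_1,\ldots,y_d]]$. Write $Q$ for the ambient free $P$-module, and define $\Phi\colon Q\to Q^d$ by $\Phi=(\Pi_j-y_j)_j$. Then $\ker\Phi=H^0(U_P,\M)$. Let $\Psi_j\colon Q^d\to Q$ be minus the $j$th projection, and put $\Theta_j=y_j-\Phi\Psi_j$. Since $\Phi\Pi_j=0$, we have $\Theta_j\Phi=0$. The following is a uniform Artin--Rees lemma; compare \cite{EH}.

\begin{lemma}
\label{AR}
Let $m\geq0$. If $q\in(y_1^{m+1},\ldots,y_l^{m+1})Q^d$ is killed by all the $\Theta_j$, then $q\in\Phi((y_1^m,\ldots,y_l^m)Q)$.
\end{lemma}

\begin{proof}
Write $q=\sum_{j\leq l}y_j^{m+1}q_j$, and let $I=(y_1^{m+1},\ldots,y_{l-1}^{m+1})$. Since $\Theta_lq=0$ and $y_l$ is a nonzerodivisor modulo $I$, we have $\Theta_lq_l\in IQ^d$. So
$$q-\Phi(y_l^m\Psi_lq_l)=\sum_{j<l}y_j^{m+1}q_j+y_l^m\Theta_lq_l$$
lies in $IQ^d$. Use induction on $l$.
\end{proof}

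Let $\overline\Phi$ be the reduction of $\Phi$ modulo $(y_1^4,\ldots,y_d^4)$, a map of finite free $B$-modules. On its source, let $\beta(v,w)\in B$ be the coefficient of the monomial $y_1^2$ in $\lambda(\Pi_1v\cdot\Pi_1w)$.

\begin{lemma}
\label{criterion}
If $v_1,\ldots,v_e,w_1,\ldots,w_e\in\ker\overline\Phi$, then $\det(\beta(v_a,w_b))$ is the constant term of a Gram determinant of $\M$. The cover $\M$ is free if and only if some such determinant is a unit in $B$.
\end{lemma}

\begin{proof}
By Lemma \ref{AR}, each element of $\ker\overline\Phi$ agrees with a section of $\M$ modulo $(y_1^3,\ldots,y_d^3)$. That replacement does not change $\beta$. For sections of $\M$, $\beta(v,w)$ is the constant term of $\lambda(vw)$. Finally, a cover is free if and only if it has a Gram determinant which is a unit.
\end{proof}

\begin{lemma}
\label{lefschetz}
Let $\M$ be a cover of $U$, with $n\geq4$, and let $\M'$ be its restriction to the punctured spectrum $U'$ of $A'=A/(x_n)$. If $\m^C$ kills the middle cohomology of $\M'$, then $\g A'$ contains $\m^{C'}A'$, with $C'$ depending only on $n$, $e$, and $C$.
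\end{lemma}

\begin{proof}
By Lemma \ref{gram}, the ideal $\g'$ of $\M'$ contains $y_j=x_j^{neC}$ for $j<n$. So a bounded number of Gram determinants generate $\g'$, and $\M'$ has a presentation of bounded rank with respect to $y$. Since $\dim A'\geq 3$, we have $H^1(U',\M')=H^0_\m(\coker\Phi)$. A representative of a torsion element of $\coker\Phi$ is killed by all the $\Theta_j$. By Lemma \ref{AR} for $k[[y]]$, with $m=0$, the torsion injects into $\coker\Phi/(y)\coker\Phi$. So $H^1(U',\M')$ has bounded length $l$.

The cokernel of $M\to H^0(U',\M')$ is the kernel of $x_n$ on the finite-length module $H^1(U,\M)$. It has the same length as the cokernel of $x_n$, which injects into $H^1(U',\M')$. So it is killed by $\m^l$, and $\m^{2el}\g'\subset\g A'$.
\end{proof}

\section{Characteristic zero}

We use four results on schemes essentially of finite type over a field of characteristic zero.
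\begin{enumerate}
\item Slc singularities are Du Bois \cite[Corollary 6.32]{Kollarsings}.
\item If a pair $(Z,\{h=0\})$ is slc, then $\{h=0\}$ is slc \cite[Theorem 2.3]{Kollarfam}. Hence, by \cite{KK}, $h$ is a nonzerodivisor on every cohomology sheaf of the dualizing complex $\omega_Z^\bullet$.
\item A normal pair $(Z,S+D)$, with $S$ reduced, is lc near $S$ if the normalization of $S$, with its different, is lc \cite{Kawakita}.
\item If $G$ is an snc divisor in a smooth variety and $\pi\colon G\to S$ is projective, then each associated prime of $R^i\pi_*\omega_G$ is the generic point of the image of a stratum of $G$ (Ambro and Fujino, \cite[Chapter 5]{Fujino}).
\end{enumerate}
The next lemma is in the spirit of Alexeev and Hacon's results on depth \cite{AH}.

\begin{lemma}
\label{product}
Let $Z$ be slc and essentially of finite type over a field of characteristic zero. Then each component of its non-Cohen-Macaulay locus is an lc center.
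\end{lemma}

\begin{proof}
After changing the ground field, we can assume that the component is a rational point $z$ of a variety over an algebraically closed field. If $z$ is not an lc center, then $(Z,\m_z^{1/m})$ is slc for some $m$. So $Z^m$, with the product of the $m$ pulled-back ideals to the power $1/m$, is slc. Hence $(Z^m,\{h=0\})$ is slc near $(z,\ldots,z)$, for a general function $h$ vanishing at that point. But the last nonzero cohomology sheaf of $\omega_Z^\bullet$ near $z$ has finite length, and by the K\"unneth formula, the same is true for $Z^m$. This contradicts (2).
\end{proof}

We need such statements for $P=\kappa[[x_1,\ldots,x_n]]$, where $\kappa$ has characteristic zero and $n\geq2$. By Popescu's theorem \cite[Tag 07GC]{Stacks}, $P$ is a filtered colimit, along local homomorphisms, of local rings $P_\alpha$ of smooth $\kappa[x]$-algebras.

\begin{lemma}
\label{descent}
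Let $Y\to\Spec P$ be a sequence of blow-ups along regular centers, and let $D$ be an snc divisor on $Y$. For large $\alpha$, these are pulled back from data of the same kind over $P_\alpha$. The relative canonical divisor, and any given ideal which is monomial in $D$, descend with the same coefficients.
\end{lemma}

\begin{proof}
Suppose that $Y$ has been descended to a regular scheme $Y_\alpha$. On each member of a finite affine cover, the next center is defined by functions which are linearly independent in $\m_q/\m_q^2$ at each of their common zeros $q$. Descend the cover and the functions. Every point of the closed fiber of $Y_\alpha$ lies under a point of $Y$, and so the functions are linearly independent there too. By properness, the descended center is regular. Since regular sequences pull back to regular sequences here, the blow-up commutes with the base change. The same argument applies to the equations of $D$. Equalities between finitely generated ideals descend.
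\end{proof}

\begin{proposition}
\label{zero}
Let $\M$ be a cover of the punctured spectrum $U$ of $P$.
\begin{enumerate}
\item If $\M$ is lc, then $H^0(U,\M)$ is a filtered colimit of slc rings essentially of finite type over $\kappa$.
\item If $\M$ is positive, then $\M$ is free.
\item If $n\geq3$ and the restriction of $\M$ to $\{x_1=0\}$ is lc, then $\M$ is free.
\end{enumerate}
\end{proposition}

\begin{proof}
Descend $\M$ to a cover $\M_\alpha$ of $\Spec P_\alpha-V(x)$. Its ring of sections $R_\alpha$ is a finite reflexive self-dual $P_\alpha$-module, and $H^0(U,\M)=\varinjlim R_\alpha$. So $R_\alpha$ is reduced and $S_2$, with trivial canonical module, and it is Cohen-Macaulay outside $V(x)$.

Suppose that $\M$ is lc. Apply Lemma \ref{descent} to a log resolution of $(x)$ and the $f_j$, using Lemma \ref{defect}(3). We find that $b\geq0$ for all divisors over $P_\alpha$. That is, the normalization of $R_\alpha$, with its conductor, is lc. A Gorenstein curve with reduced conductor is nodal, and so $R_\alpha$ is slc. This proves (1). If $\M$ is positive, the same resolution shows that no lc center is contained in $V(x)$. By Lemma \ref{product}, $R_\alpha$ is Cohen-Macaulay, hence free over $P_\alpha$. This proves (2).

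For (3), apply the proof of (1) to $P/(x_1)=\varinjlim P_\alpha/(x_1)$. By inversion of adjunction on the normalization, $(\Spec R_\alpha,\{x_1=0\})$ is slc. So again $R_\alpha$ is slc, with no lc center contained in $V(x)$.
\end{proof}

\section{Lifting cohomology classes}

\begin{theorem}
\label{lifting}
Let $B$ be a local ring with residue field $\kappa$ of characteristic zero, such that every element of the maximal ideal is nilpotent. Let $\M$ be a presented cover over $B[[y_1,\ldots,y_d]]$ whose reduction $\M_0$ over $P=\kappa[[y]]$ is lc. Then
$$H^j(U_{B[[y]]},\M)\to H^j(U_P,\M_0)$$
is surjective for $1\leq j\leq d-2$.
\end{theorem}

Note that the kernel of $B[[y]]\to P$ may contain elements that are not nilpotent. The idea is that the classes come from the closed fiber of an embedded resolution, and that this fiber is unchanged by perturbations of high order in $y$.

\begin{proof}
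Let $z\in\T(B[[y]])$ and $z_0\in\T(P)$ be the corresponding points. Multiply the columns of each $\Pi_j$ by a high power of $y_j$. This gives sections $w_1,w_2,\ldots$ generating the universal cover on $\T$, whose characteristic polynomials have all non-leading coefficients in $(y)O(\T)$. They embed $\Spec\M_0$ in $W=\Spec\kappa[[y,w]]$. Its closure $X$ is the union of $\Spec\M_0$ and the closed point $o$.

Let $\pi\colon W'\to W$ be a log resolution of the ideal of $X$, obtained by blowing up $o$ and then regular centers over $X$ having normal crossings with the exceptional divisors. Write $\pi^{-1}(X)_{\mathrm{red}}=G+F$, where $F=\pi^{-1}(o)_{\mathrm{red}}$. We first show that, for $1\leq j\leq d-2$, the natural maps satisfy
\begin{equation}
\label{three}
H^j(G\cap F,O)\xleftarrow{\ \cong\ }H^j(G,O)\twoheadrightarrow H^j(G-F,O)\xleftarrow{\ \cong\ }H^j(U_P,\M_0).
\end{equation}

The two isomorphisms are a form of Schwede's criterion for Du Bois singularities \cite{Schwede}. In our setting, we use cdh cohomology of $O$; see \cite[section 2]{GM}. It commutes with filtered colimits of rings and satisfies descent for abstract blow-ups. It agrees with Zariski cohomology for Du Bois varieties, and for regular or snc excellent $\Q$-schemes. By Proposition \ref{zero}(1), it therefore also agrees with Zariski cohomology on open subsets of $\Spec R$, where $R=H^0(U_P,\M_0)$. Descent for $\pi$ gives $R\Gamma_{\mathrm{cdh}}(X,O)=R\Gamma(G+F,O)$, and likewise over open subsets of $X$. In particular, $R\pi_*O_G=O_X$ outside $o$. Also, $R\Gamma(F,O)=\kappa$, since this holds after the first blow-up and is preserved by the later ones. So $R\Gamma(G,O(-F))$ is the relative cdh cohomology of $(X,o)$. By descent for $\Spec R\to X$, that is the Jacobson radical of $R$, in degree zero. This gives both isomorphisms in \eqref{three}.

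For the surjectivity, we show that $H^{j+1}_F(G,O)=0$. By duality, this group is Matlis dual to the module $N=H^{-j-1}(G,\omega_G^\bullet)$. Outside $o$, we have $R\pi_*\omega_G^\bullet=\omega_X^\bullet$, which lies in degree $-d$ because $X-o$ is Cohen-Macaulay. So $N$ has finite length. No stratum of $G$ lies in $F$, and so there is a function $h\in\m_o$ which does not vanish identically on any stratum. This property holds for the descended data of Lemma \ref{descent}. By the Ambro--Fujino theorem and passage to the colimit, $h$ is injective on $N$. So $N=0$, proving \eqref{three}.

We now choose a constant. Let $q_1,q_2,\ldots\in P[w]$ generate the ideal $I_X$. View them as sections of the universal cover over $\T\times_{\Z[y]}\Spec P$. For some $c_1$, the non-leading coefficients of their characteristic polynomials, multiplied by any $y_j^{c_1}$, are polynomials over $P$ in the coordinates of $\T$. These polynomials vanish at $z_0$. For some $c_2$, we have $\m_o^{c_2}O_{W'}\subset I_XO_{W'}$ outside $G$. Fix $C>c_1+ec_2$.

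Choose a coefficient field $\kappa\subset B$, and write
$$z=z_0+\sum_{|\alpha|\leq C}u_\alpha y^\alpha.$$
Here the entries of $u_\alpha$ are nilpotent elements of $B$ for $|\alpha|<C$, and power series with nilpotent coefficients for $|\alpha|=C$. They are all topologically nilpotent, and so they define a homomorphism $\kappa[[y,u]]\to B[[y]]$, with $u$ now a finite set of variables. Its image $T$ is noetherian, and $z\in\T(T)$. The sections $w$ embed the spectrum $Z$ of the resulting cover of $U_T$ as a closed subscheme of $\{y\neq0\}$ in $W^+=\Spec\kappa[[y,w,u]]$. It suffices to lift classes from $X-o=Z\cap\{u=0\}$ to $Z$.

Write $\pi$ also for the flat base change of $\pi$ to $W^+$. Let $Z_m$ be the $m$th infinitesimal neighborhood of $Z$, and let $G_m$ be the schematic closure of $\pi^{-1}(Z_m)$. It is projective over $W^+$ and contains $G$.

{\it The closed fiber of $G_m$ is $G\cap F$, as a set.} Otherwise, there is a map from a discrete valuation ring, with valuation $v$, sending the generic point into $\pi^{-1}(Z)$ and the closed point into $F-G$. Put $v(y)=\min_jv(y_j)$, which is finite and positive. Nilpotents vanish in this ring, and so $z\equiv z_0\pmod{(y)^C}$ there. Each $q_l$ satisfies its characteristic polynomial. Hence
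$$v(I_X)\geq (C-c_1)v(y)/e>c_2v(y),$$
contrary to the choice of $c_2$.

For any projective $\kappa$-scheme whose reduction is $G\cap F$, restriction on $H^j(O)$ is surjective. Indeed, over the complex numbers, every class on the snc variety $G\cap F$ comes from the constant sheaf \cite{DJ}. By the theorem on formal functions and the Mittag-Leffler condition, $H^j(G_m,O)\to H^j(G\cap F,O)$ is surjective. So, by \eqref{three}, for each $\eta\in H^j(X-o,O)$ and each $m$, there is a class $\xi\in H^j(\pi^{-1}(Z_m),O)$ which restricts to $\pi^*\eta$ on $G-F$.

Finally, $R\pi_*O=O$ on $W^+$. By the Artin--Rees form of the theorem on formal functions, the cones of $O_{Z_m}\to R\pi_*O_{\pi^{-1}(Z_m)}$ form a pro-zero system. So, for $m$ large, the restriction of $\xi$ to $\pi^{-1}(Z)$ is $\pi^*\zeta$ for some $\zeta\in H^j(Z,O)$. By the last isomorphism in \eqref{three}, $\zeta$ lifts $\eta$.
\end{proof}

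\section{The limit of a sequence of covers}
\label{limitsection}

Fix $n\geq3$. Let $A_i=k_i[[x_1,\ldots,x_n]]$, where the characteristic of $k_i$ tends to infinity. Let $\M_i$ be a cover of degree $e$ of the punctured spectrum, with defect at most $c$, and with module of sections $M_i$.

Fix a nonprincipal ultrafilter. The symbol $\prod$ denotes an ultraproduct, limits are taken along the ultrafilter, and statements about $i$ are meant for almost all $i$. The field $K=\prod k_i$ has characteristic zero. Taking coefficients gives a surjection
$$A^*=\prod A_i\to\widehat A=K[[x]],\qquad f\mapsto\widehat f.$$
Let $\g^*\subset A^*$ be generated by the sequences of Gram determinants, and let $\widehat\g$ be its image in $\widehat A$. Then $\prod M_i$ defines a cover $\M^*$ of $\Spec A^*-V(\g^*)$, and hence a cover $\widehat\M$ of $\Spec\widehat A-V(\widehat\g)$. By Lemma \ref{frobenius}, $\widehat\g\neq0$ and $\widehat\M$ is generically \'etale.

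Elements of $A^*$ whose images form a system of parameters of $\widehat A$ define a change of parameters of bounded degree. By Lemma \ref{defect}(1), this gives a sequence of the same kind, with a larger $e$.

\begin{lemma}
\label{limit}
The cover $\widehat\M$ has defect at most $c$. If the $\M_i$ are positive, so is $\widehat\M$.
\end{lemma}

\begin{proof}
A divisor over the closed point of $\widehat A$ appears on a smooth birational model of affine space over $K$. By \L o\'s's theorem, it gives divisors over the closed points of the $A_i$. They have the same log discrepancy and the same order on $\m$. They have the same order on $f_j$ if $\widehat f_j\neq0$, and orders tending to infinity if $\widehat f_j=0$. So the values of $b$ agree.
\end{proof}

\begin{lemma}
\label{heightone}
After a change of parameters, $\widehat\g$ is contained in no prime of height at most 1, and the fibers of $\widehat\M$ over such primes are local complete intersections.
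\end{lemma}

\begin{proof}
We begin with curves. Let $\kappa'$ be algebraically closed of characteristic zero, and let $S$ be a generically \'etale cover of $\Spec\kappa'[[y]]$ with $b(\ord_y)\geq0$. Its normalization $S'$ is a product of discrete valuation rings, with ramification indices $e_w$. Since $S$ is self-dual, it contains the dual of $S'$ with respect to $\lambda$. On each factor, that dual is generated by an element of valuation $w(J)-(1-1/e_w)\leq1/e_w$. So $S$ is the inverse image in $S'$ of one of the finitely many subalgebras of $S'/\mathrm{rad}(S')=\kappa'\times\cdots\times\kappa'$. In particular, $S$ is seminormal and Gorenstein, hence at worst nodal. By Lemmas \ref{limit} and \ref{defect}(3), the second assertion of the lemma follows from the first.

Choose a sequence of Gram determinants $y$ with $\widehat y\neq0$. We can assume that $\widehat y$ is not a unit, and change parameters so that $A_i=k_i[[u]][[y]]$, with $u=(u_1,\ldots,u_{n-1})$. There are free modules $Q_i$ with $Q_i\subset M_i\subset y^{-1}Q_i$. The Gram determinant of a basis of $Q_i$ is a unit times a bounded power of $y$. So it suffices to show that $\widehat\g\not\subset(y)$.

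Since $M_i$ is reflexive, $M_i/Q_i$ is a saturated submodule of $y^{-1}Q_i/Q_i=k_i[[u]]^e$. Let $B$ be the localization of $\prod k_i[[u]]$ at the kernel of its map to $K[[u]]$. This is a normal local domain, with residue field $\kappa=\Frac K[[u]]$ and some fraction field $L$. The modules $M_i/Q_i$ define a subspace $\Lambda\subset L^e$. The covers $M_i[1/y]$ make $B((y))^e$ into a cover, and the lattice $L[[y]]^e+y^{-1}\Lambda$ is a self-dual subalgebra of $L((y))^e$.

Let $V\subset L$ be a valuation ring dominating $B$. Then $\Lambda_V=\Lambda\cap V^e$ is a direct summand of $V^e$, and
$$V[[y]]^e+y^{-1}\Lambda_V=(L[[y]]^e+y^{-1}\Lambda)\cap V((y))^e$$
is a free $V[[y]]$-module and a subalgebra. Its Gram determinant is a unit in both $L[[y]]$ and $V((y))$, hence in $V[[y]]$. Reducing to the algebraic closure of the residue field of $V$ gives a curve $S$ as above, whose generic fiber is a base change of that of $\widehat\M$. So the reduction of $\Lambda_V$ is one of finitely many subspaces defined over $\overline\kappa$, independent of $V$.

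It follows that the closure of the point $\Lambda$ in the Grassmannian over $B$ has finite closed fiber. Being proper, it is finite over $B$, by Zariski's main theorem. Since $B$ is normal, it is a section. Thus $\Lambda\cap B^e$ is a direct summand of $B^e$, and the previous paragraph applies with $B$ in place of $V$. Take a basis for the resulting lattice, with coordinates in $B$ or $y^{-1}B$, and clear denominators. Since $M_i/Q_i$ is saturated, we obtain elements of $\prod M_i$ whose Gram determinant has nonzero image in $K[[u]]$.
\end{proof}

We also need limits taken at other scales. Write $A_i=k_i[[t]][[y_1,\ldots,y_d]]$, with $d=n-1$, and suppose that the $\M_i$ have presentations of bounded rank with respect to $y$. Let $N_i$ be integers tending to infinity. For $f\in\prod k_i((t))$, put
$$\nu(f)=\lim\ \ord_t(f_i)/N_i\in[-\infty,\infty].$$
Then $B=\{\nu\geq0\}$ is a valuation ring, with maximal ideal $\n=\{\nu>0\}$ and with residue field $\kappa$ of characteristic zero. The homomorphism $A^*\to B[[y]]$ gives a presented cover $\M_B$ over $B[[y]]$. Let $\M_0$ be its reduction over $\kappa[[y]]$.

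\begin{lemma}
\label{scale}
The cover $\M_0$ is lc.
\end{lemma}

\begin{proof}
It is generically \'etale by Lemma \ref{frobenius}. Suppose that $b(\ord_E)<0$ for a divisor $E$ over the origin, on a smooth model over $\overline\kappa$. In formal coordinates $s_1,\ldots,s_d$ at a general point of $E=\{s_1=0\}$, write $y=\gamma(s)$. Let $v$ be the monomial valuation with weights $(m,1,\ldots,1)$. For $m$ large and some $j$ with $f_{e-j}\neq0$, we have
\begin{equation}
\label{violation}
\sum_lv(s_l)+v(\Jac\gamma)<\frac{v(\gamma^*f_e)-v(\gamma^*f_{e-j})}{j}.
\end{equation}
We can truncate $\gamma$ to a polynomial map without changing these numbers.

The coefficients of $\gamma$ lie in a finite extension of $\kappa$. By lifting the minimal polynomial of a primitive element, lift them to elements with $\nu\geq0$ in $\prod L_i$, where $L_i/k_i((t))$ has bounded degree. These extensions are tame, so $L_i=k_i'((t'))$ with $k_i'/k_i$ separable and $t$ a constant times a power of $t'$. We can take the lifts to be Laurent polynomials in $t'$, and lift zero coefficients to zero. This gives separable generically finite rational maps $(t',s)\mapsto(t,\gamma_i(s))$.

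Let $v_i$ be the monomial valuation on $k_i'(t',s)$ with $v_i(s_l)=v(s_l)$ and $v_i(t)=\tau_i>0$. Given finitely many elements with $\nu=0$, including $t$, we can choose rational numbers $\tau_i$ so that their values under $v_i$ tend to 0, while $\tau_iN_i\to\infty$. Then the values of all elements with $\nu>0$ tend to infinity. Do this for the coefficients with $\nu=0$ of $\gamma_i$, of $\Jac\gamma_i$, and of the pullbacks of $f_e$ and $f_{e-j}$, truncated at a high order in $y$. The omitted terms have large value, because their coefficients lie in $k_i[[t]]$. So each term of \eqref{violation} is the limit of the corresponding term for $v_i$.

The restriction of $v_i$ to $A_i$ is divisorial and centered at $\m$, with $v_i(\m)\leq\tau_i$. Its log discrepancy is at most that of $dt\,dy$ at $v_i$, which is $\tau_i+\sum v(s_l)+v_i(\Jac\gamma_i)$. Since $\tau_i\to0$, \eqref{violation} contradicts the inequality $b(v_i)\geq-c\,v_i(\m)$.
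\end{proof}

\section{Bounding the middle cohomology}

\begin{theorem}
\label{bounded}
Given $n\geq3$, $e$, and $c$, there are numbers $p_0$ and $C$ with the following property. Let $k$ have characteristic $p>p_0$. Then $\m^C$ kills the middle cohomology of every cover of the punctured spectrum of $k[[x_1,\ldots,x_n]]$ with degree $e$ and defect at most $c$.
\end{theorem}

For $n=3$, we use Elkik's approximation theorem \cite[Th\'eor\`emes 1 and 2]{Elkik}, in the following form.

\begin{theorem}
\label{elkik}
Let $P$ be a noetherian ring, complete with respect to an ideal $I$. Let $\mathcal F$ be a finite system of polynomials in $P[Z_1,\ldots,Z_l]$ whose zero scheme is smooth over $P$ outside the zero set of an ideal $H$. For each $h$, there is an $r$ such that the following holds for all large $m$. If $z\in P^l$ has $\mathcal F(z)\equiv0\pmod{I^m}$ and $I^h\subset H(z)$, then $\mathcal F$ has a zero congruent to $z$ modulo $I^{m-r}$.
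\end{theorem}

\begin{proof}[Proof of Theorem \ref{bounded}]
We use induction on $n$, for all $e$ and $c$ at once. If the theorem fails, there is a sequence as in section \ref{limitsection} such that $\m^i$ does not kill the middle cohomology of $\M_i$. After any change of parameters of bounded degree, it remains true that no fixed power of $\m$ kills these groups. Put $d=n-1$.

We first arrange that $\widehat\g$ has height at least $d$. For $n=3$, this is Lemma \ref{heightone}. For $n\geq4$, the inductive hypothesis applies to the generic hyperplane, by Lemma \ref{defect}(2). The ideal $\g$ commutes with flat base change. So, by Lemma \ref{lefschetz}, its restriction to that hyperplane contains a fixed power of the maximal ideal. By Nakayama's lemma, a bounded number of Gram determinants suffice for that. Hence $\widehat\g$ has height at least $d$.

Choose $y_1,\ldots,y_d\in\g^*$ and $t\in A^*$ whose images form a system of parameters of $\widehat A$. If $n=3$, Lemma \ref{heightone} lets us also require that $\M^*$ have local complete intersection fibers over $U_{A^*}$, since that is an open condition. Change parameters so that $A_i=k_i[[t]][[y]]$. The condition on fibers persists, because the old $A^*$ is a finite flat complete intersection over the new one. Multiplication by $y_j$ on $M_i$ factors through a free module of bounded rank, and so the covers have presentations given by a point $z\in\T(A^*)$.

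Let $N_i$ be the least value of $\ord_tg(t,0)$ for $g$ in the new ideal $\g_i\subset A_i$. It is finite, and it is attained by a Gram determinant $g_i$. The elements $y_j$ and $t^{N_i}$ kill the middle cohomology of $\M_i$, and so $N_i\to\infty$. Define $B$, $\M_B$, and $\M_0$ using these numbers. By Lemma \ref{scale}, $\M_0$ is lc. We reach a contradiction in each of three cases.

\medskip
{\it Case 1: $d=2$.} Let $\mathcal F$ be equations for $\T$, and let $H$ define the complement of its smooth locus over $\Z[y]$. By the condition on fibers, $(y)^h\subset H(z)$ for some $h$. Let $z_0\in\T(\overline\kappa[[y]])$ be the reduction of $z$. We apply Theorem \ref{elkik} to $P=\overline\kappa[[s,y]]$, $I=(y)$, and the system
$$\mathcal F(z_0+sZ)/s=0.$$
This system is smooth outside the zero set of $H(z_0+sZ)$. Indeed, its Jacobian matrix is that of $\mathcal F$, and every linear relation among the equations $\mathcal F$ gives one among the new equations. Fix $m$ large.

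Since $B$ is a valuation ring, the matrix $\overline\Phi$ of $\M_B$ can be diagonalized by invertible row and column operations. Let $B_1\subset B$ be a finitely generated $\Q$-algebra over which these operations and their inverses are defined, as well as $z$ and the inclusion $(y)^h\subset H(z)$ modulo $(y)^m$. By choosing a curve in $\Spec(B_1\otimes\overline\kappa)$, we get a homomorphism $\varphi\colon B_1\to\overline\kappa[[s]]$ which lifts $B_1\to\kappa$ and kills no nonzero diagonal entry of $\overline\Phi$. So the kernel of $\overline\Phi$ over $B_1$ commutes with both base changes, to $B$ and to $\overline\kappa[[s]]$.

Modulo $(y)^m$, we can write $\varphi(z)=z_0+sZ$, and $Z$ satisfies the hypotheses of Theorem \ref{elkik}. So there is a point $z'\in\T(P)$ with $z'\equiv z_0\pmod s$ and $z'\equiv\varphi(z)\pmod{(y_1^4,y_2^4)}$. The sections of the corresponding cover form a self-dual reflexive $P$-module. Since $P$ has dimension 3, they define a cover of the whole punctured spectrum of $P$. Its restriction to $\{s=0\}$ is lc, and so it is free, by Proposition \ref{zero}(3).

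By Lemma \ref{criterion}, the form $\beta$ on $\ker\overline\Phi$ has an $e\times e$ minor which is a unit in $\overline\kappa[[s]]$. So it has one which is a unit in $B$. Clear denominators by a sequence of powers of $t$ with $\nu=0$, and apply Lemma \ref{criterion} over $k_i[[t]]$. We obtain Gram determinants $g$ of $\M_i$ with $\ord_tg(t,0)/N_i\to0$. This contradicts the definition of $N_i$.

\medskip
{\it Case 2: $d\geq3$ and $\M_0$ is free.} Take vectors over $\kappa$ as in Lemma \ref{criterion}, lift them to $B$, and clear denominators as before. We get vectors over $k_i[[t]]$ which are killed by $\overline\Phi$ modulo $t^{N_i''}$, and for which $\det\beta$ has order $N_i'$, where
$$\lim N_i'/N_i=0<\lim N_i''/N_i.$$
Apply Lemma \ref{criterion} over $k_i[[t]]/(t^{N_i''})$. For $1\leq j\leq d-2$, the group $H^j(U_{A_i},\M_i/t^{N_i''})$ is killed by $y$ and by Gram determinants, hence by $t^{N_i'}$. So $H=H^j(U_{A_i},\M_i)$ satisfies $t^{N_i'}H\subset t^{N_i''}H$.

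The complement of $U_{A_i}$ in the punctured spectrum has codimension $d$. So $H$ is the $j$th middle cohomology group of $\M_i$, which has finite length, and $t^{N_i'}H=0$. The remaining middle group, in degree $d-1$, is dual to the one in degree 1 by \eqref{pairing}. By Lemma \ref{gram}, $N_i\leq neN_i'$, a contradiction.

\medskip
{\it Case 3: $d\geq3$ and $\M_0$ is not free.} By \eqref{pairing}, there are middle cohomology classes of $\M_0$, of degrees $j$ and $d-1-j$, whose pairing is 1. Let $\epsilon=(t^{N_i})\in B$. Since $\nu(\epsilon)=1$, every element of $\n$ is nilpotent in $B'=B/(\epsilon^2)$. By Theorem \ref{lifting}, both classes lift to the cover over $B'[[y]]$. The residue of their product is then a unit in $B'$. On the other hand, $\epsilon$ lies in the ideal generated by $y$ and the Gram determinant $(g_i)$. So multiplication by $\epsilon$ on this cover factors through a trivial bundle, and it kills both classes. Thus $\epsilon=0$ in $B/(\epsilon^2)$, a contradiction.
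\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{centers}]
Let $R$ be the local ring at the generic point of a component of the non-Cohen-Macaulay locus. It has dimension at least 3, and we may as well call that dimension $n$. Suppose that every divisor centered at the closed point has discrepancy greater than $-1$. After a finite \'etale extension and completion, the maximal ideal has a reduction $(x_1,\ldots,x_n)$, and $R$ is finite over $A=k[[x]]$, of degree equal to its multiplicity. Since $R$ is Cohen-Macaulay outside the closed point and $\Hom_A(R,A)\cong R$, it defines a cover of the punctured spectrum of $A$. For $p>e$, this cover is positive. It is not free.

Suppose that this happens for arbitrarily large $p$, giving a sequence $\M_i$. By Theorem \ref{bounded} and Lemma \ref{gram}, $\g_i$ contains a fixed power of $\m$. So there are $y_1,\ldots,y_n\in\g^*$ giving a system of parameters of $\widehat A$. After that change of parameters, the $\M_i$ have presentations of bounded rank over $k_i[[y]]$. Their limit is a presented cover of the punctured spectrum of $K[[y]]$. It is positive by Lemma \ref{limit}, hence free by Proposition \ref{zero}(2). By Lemma \ref{criterion}, freeness is a condition on the finite matrices $\overline\Phi$ and $\beta$. So $\M_i$ is free for almost all $i$, a contradiction.
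\end{proof}

\begin{proof}[Proof of Theorem \ref{mainintro}]
Take $p>r$, and work locally. The cyclic covers associated to $K_X$ and $D$ give a normal variety $X'$, finite over $X$ of degree at most $r^2$, tame, and \'etale in codimension 1. Then $X'$ is klt, $K_{X'}$ is Cartier, and the multiplicities of $X'$ are at most $r^2e$. By Theorem \ref{centers}, $X'$ is Cohen-Macaulay for $p$ large. Both $O_X$ and $O_X(D)$ are direct summands of the pushforward of $O_{X'}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{embedding}]
We can assume that the field $k$ is algebraically closed. Let $n=\dim X$. It suffices to show that the multiplicity $e$ at a closed point is at most $\binom{N+n}{n}$. (For $F$-pure rings, a bound of this kind is due to Huneke and Watanabe \cite{HunekeW}.) Let $R$ be the completed local ring, finite of degree $e$ over $A=k[[x]]$ as above.

For a rational top-degree form $\theta$ on $R$, let $|\theta|$ be its least log discrepancy at an extension of the $\m$-adic valuation of $A$. The associated graded module $\Gamma$ of this filtration has rank $e$ over the homogeneous localization of $k[x]$. The Cartier operator $\mathcal C$ preserves $\omega_R$ and satisfies $|\mathcal C\theta|\geq|\theta|/p$. The induced map $\Gamma\to\Gamma$, which divides degrees by $p$, is surjective, since the Cartier operator is surjective on rational top-degree forms on each divisor.

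Choose finitely many $\theta_j\in\omega_R$ whose leading terms span $\Gamma$. Then the images under $\mathcal C^m$ of the leading terms of the $x^\alpha\theta_j$, for $0\leq\alpha_l<p^m$, also span $\Gamma$. For $m$ large, they have degree less than $n+1$. So $\omega_R$ contains $e$ forms with linearly independent leading terms of degree less than $n+1$. Since $R$ is canonical, every $\theta\in\m_R^{n+1}\omega_R$ has $|\theta|\geq n+1$. As $\omega_R\cong R$, we get $e\leq\dim_kR/\m_R^{n+1}\leq\binom{N+n}{n}$.
\end{proof}

\begin{remark}
In Theorem \ref{mainintro}, suppose that $(X,S)$ is plt and $rS$ is Cartier. Then $O_X(-S)$ is Cohen-Macaulay, and so $S$ is Cohen-Macaulay. Being regular in codimension 1, $S$ is normal. This answers Bernasconi's question on plt centers \cite[Question 1]{Bernasconi} for bounded multiplicity and index.
\end{remark}

\begin{remark}
\label{wild}
Here is a version of the example in \cite{ABP} with $K_X$ Cartier, for every $p\geq3$. Let $G=\Z/p$ act by translation on an ordinary elliptic curve $E$. Let $S$ be the cone over $E$ with respect to an ample line bundle pulled back from $E/G$. Let $C$ be a $G$-invariant affine neighborhood of the point at infinity on the curve $y^p-y=x^{p-1}$, where $G$ acts by $y\mapsto y+1$. (This curve is suggested in \cite{Totaro} for a similar purpose.) The invariant form $x^{p-3}dx$ generates $\omega_C$ at the fixed point, and so $X=(S\times C)/G$ has $K_X$ Cartier.

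The group acts freely on $S'\times C$, where $S'$ is the minimal resolution of $S$. So $X$ has a resolution with one smooth exceptional divisor, which has discrepancy $-1$ and maps onto a curve. Thus $X$ is lc, and no closed point is an lc center. On $S\times C$, the action is free outside one point. By Fogarty \cite[Proposition 4]{Fogarty}, the image of that point is an isolated non-Cohen-Macaulay point of $X$.
\end{remark}

\end{document}
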